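\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Global density of reducible cocycles]{A short proof of the global density of
reducible quasiperiodic cocycles in compact Lie groups}
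\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasiperiodic cocycles, reducibility, compact semisimple Lie groups, degree}

\begin{document}

\begin{abstract}
We consider smooth one-frequency cocycles in a compact connected semisimple Lie group.
We prove that, over every irrational rotation, reducible cocycles are $C^\infty$-dense
among those homotopic to constants. For recurrent Diophantine rotations this is the
global density theorem of Karaliolios, which extends a theorem of Krikorian on $SU(2)$.
Our proof uses neither renormalization nor K.A.M. theory. We first bring the degree of
the cocycle down to zero, by computing a second derivative of its complexified Lyapunov
exponent. We then show that the iterates of a polynomial cocycle of degree zero satisfy
an almost exact linear relation. An explicit formula turns this relation into a
conjugation.
\end{abstract}

\maketitle

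\section{Introduction}

Let $G$ be a compact connected semisimple Lie group, let $\T=\R/\Z$, and let $\alpha$ be
irrational. A smooth loop $A:\T\to G$ defines the \emph{quasiperiodic cocycle}
\[
(\alpha,A):\T\times G\to\T\times G,\qquad (x,S)\mapsto(x+\alpha,A(x)S).
\]
These cocycles form the space $SW^\infty_\alpha(\T,G)$, which we identify with
$C^\infty(\T,G)$. The iterates are $(\alpha,A)^n=(n\alpha,A_n)$, where $A_0=I$, $A_1=A$
and
\begin{equation}\label{eq:cocycle}
A_{n+m}(x)=A_n(x+m\alpha)A_m(x),\qquad n,m\in\Z .
\end{equation}
The cocycle is \emph{reducible} if $A(x)=Z(x+\alpha)SZ(x)^{-1}$ for some constant
$S\in G$ and some $Z\in C^\infty(\T,G)$. This is the discrete form of a Floquet
representation. Such a representation can fail to exist even close to constants
\cite{El02}, and one asks whether it can be restored by an arbitrarily small
perturbation.

Close to constants, and for Diophantine $\alpha$, Krikorian gave a positive answer by
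K.A.M. methods, up to a finite covering of the circle \cite{Kr99}. He then removed the
closeness assumption for $G=SU(2)$ and almost every $\alpha$ \cite{Kr01}. Fr\k{a}czek
\cite{Fr04} extended this to all \emph{recurrent Diophantine} $\alpha$, those whose
orbit under the Gauss map returns infinitely often to a fixed Diophantine class. Under
the same condition, Karaliolios \cite{Ka16} proved global density for every $G$. His
proof renormalizes the cocycle towards a periodic geodesic, and then studies three local
problems: regular geodesics by the Nash--Moser theorem, constants by a K.A.M. scheme with
resonances, and singular geodesics by a second such scheme. More recently, Hou, Pan and
Zhou \cite{HPZ24} obtained almost reducibility of analytic $SO(3)$ cocycles of degree
zero over every irrational rotation; see also \cite{Ka26}, and \cite{GJY26} for unitary
groups. These works again combine renormalization with a local theory.

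The purpose of this paper is to prove the global density theorem directly. The argument
needs no arithmetic condition.

\begin{theorem}\label{thm:main}
Let $G$ be a compact connected semisimple Lie group and let $\alpha$ be any irrational
number. The closure of the set of reducible cocycles in $SW^\infty_\alpha(\T,G)$ is the
set of cocycles homotopic to constants.
\end{theorem}

An arbitrary cocycle becomes homotopic to constants after $m$ iterations, where $m$ is
the order of the class of $A$ in the finite group $\pi_1(G)$.

\begin{theorem}\label{thm:iterate}
With $G$ and $\alpha$ as above, let $(\alpha,A)\in SW^\infty_\alpha(\T,G)$, and let
$m\ge1$ be such that $(\alpha,A)^m$ is homotopic to constants. Then $(\alpha,A)^m$ is a
limit of reducible cocycles in $SW^\infty_{m\alpha}(\T,G)$, and hence also in the space
$SW^\infty_{m\alpha}(m\T,G)$ of $m$-periodic cocycles.
\end{theorem}

These statements contain the main theorem of \cite{Ka16} (Theorems 1.1 and 1.2 and \S3.4
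of the arXiv version), where $\alpha$ is recurrent Diophantine and the approximating
cocycles are $m$-periodic. That memoir also proves a separate theorem, on almost
torus-reducibility, which we do not treat.

\subsection*{Plan of the proof}
We work with loops whose entries are trigonometric polynomials, which are dense. The
\emph{degree} of a cocycle, defined in Section~\ref{sec:degree}, measures the linear
growth of the derivatives of its iterates. There are two steps.

In Section~\ref{sec:nonzero} we show that a non-zero degree can always be lowered. A
small imaginary shift of $x$ makes such a cocycle dominated, so that its Lyapunov
exponent becomes a smooth function of the cocycle. On average over the Fourier modes of
the perturbation, the second derivative of this function is negative.

In Section~\ref{sec:zero} we treat degree zero. Up to an exponentially small error, the
first $q$ iterates then involve only a small multiple of $q$ Fourier modes. They are
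therefore almost linearly dependent. Given a relation $\sum\gamma_nA_n\approx0$ with
$\gamma_0=1$, the logarithmic derivative of the conjugation that we seek is essentially
\[
2\pi i\sum_{n\ne0}\frac{\gamma_nA_n(x)}{1-e^{2\pi in\alpha}} .
\]
This one formula takes the place of both renormalization and the K.A.M. iteration.

\subsection*{Origin of the ideas}
The degree, its definition by the ergodic theorem, its quantization, and the strategy of
lowering it by successive perturbations come from \cite{Kr01,Fr04,Ka16}. The use of
complex phases goes back to Herman \cite{He83} and Avila \cite{Av15}. For dominated
cocycles, the integrality of the slope of the Lyapunov exponent and the formula for its
first variation are known \cite{Ru79,Av15,AJS14}. Producing invariant cones by a small
imaginary shift is an idea of Avila and Krikorian \cite{AK15}. The identification of the
degree with Avila's acceleration is due to Hou, Pan and Zhou \cite{HPZ24}. That slow
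growth on a complex strip should lead to very accurate conjugations is the theme of
Avila's work on almost reducibility \cite{Av10}. Our dimension count imitates the
Thue--Siegel construction of auxiliary polynomials.

Whatever we need from this list is proved below. The only outside results used, beyond
basic analysis and Lie theory, are the general facts stated in Section~\ref{sec:tools}.
We have not found in the literature the averaged second variation of
\S\ref{sec:variation} or the construction of Section~\ref{sec:zero}.

\section{Tools from algebra, analysis and arithmetic}\label{sec:tools}

\subsection{Algebra}
Fix an embedding $G\subset U(d)$. The Lie algebra $\g$ of $G$ satisfies $\g=[\g,\g]$, so
it consists of traceless skew-Hermitian matrices. A loop in $G$ is \emph{polynomial} if
its entries are trigonometric polynomials.

\begin{theorem}[{\cite[Proposition 3.5.3]{PS86}}]\label{thm:PS}
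Polynomial loops are dense in $C^\infty(\T,G)$.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme 3.4]{Bo61}}]\label{thm:Borel}
If $G$ is simply connected, the centralizer of every element of $G$ is connected.
\end{theorem}

The exponential map of a compact connected group is onto. So if $G$ is simply connected
and $S,M\in G$ commute, then $M=e^H$ for some $H\in\g$ that commutes with $S$.

\subsection{Analysis}
We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_s$ for the $C^s$ norm on the
real line. Unmarked integrals are taken in $x$ over $\T$. The next statement is
{\L}ojasiewicz's inequality \cite[\S6]{BM88} for the real-analytic function
$\tr\big((SM-MS)^*(SM-MS)\big)$ on the compact manifold $G\times G$.

\begin{theorem}\label{thm:Loj}
There are $C,\nu>0$ such that every pair $(S,M)\in G\times G$ is within distance
$C\|SM-MS\|^{\nu}$ of a commuting pair in $G\times G$.
\end{theorem}

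Let $W$ be a Hermitian space with $2\le\dim W<\infty$, and let $F:\T\to GL(W)$ be
continuous. The cocycle $(\alpha,F)$ is \emph{dominated} if there are a continuous
family of rank-one projections $P(x)$ and constants $C>0$, $\theta\in(0,1)$ such that,
with $Q=I-P$,
\begin{equation}\label{eq:dom}
P(x+\alpha)F(x)=F(x)P(x),\qquad \|F_n(x)Q(x)\|\le C\theta^n\|F_n(x)P(x)\|\quad(n\ge0).
\end{equation}
Given a continuous family $\Pi(x)$ of rank-one orthogonal projections and $\sigma>0$,
define the cones $\Cone_\sigma(x)=\{w\in W:|w-\Pi(x)w|\le\sigma|\Pi(x)w|\}$. We use the
classical cone criterion; see for instance \cite[\S\S3 and 6]{AJS14}.

\begin{theorem}\label{thm:cone}
Suppose that $F_n(x)\Cone_\sigma(x)\subset\Cone_{\sigma'}(x+n\alpha)$ for all $x$, for
some $n\ge1$ and some $\sigma'<\sigma$. Then $(\alpha,F)$ is dominated. The range of
$P(x)$ lies in $\Cone_\sigma(x)$, and its kernel meets $\Cone_\sigma(x)$ only at $0$.
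The family $P$ is unique, persists under $C^0$-small perturbations of $F$, and depends
holomorphically on $F$.
\end{theorem}

We recall the reason. The lines in $\Cone_\sigma(x)$ form a complex ball, and so do the
hyperplanes meeting $\Cone_\sigma(x)$ only at $0$. By the Schwarz lemma, $F_n$ contracts
the first family of balls and $F_n^{-1}$ the second. The range and the kernel of $P$ are
the uniform limits of the iterates.

\subsection{Arithmetic}
The letter $q$ always stands for the denominator of a continued fraction convergent of
$\alpha$. The only property of these numbers that we use is the following \cite{Kh64},
which holds for every irrational $\alpha$:
\begin{equation}\label{eq:cf}
\dist(n\alpha,\Z)\ge\frac1{2q}\qquad\text{for }0<|n|<q .
\end{equation}

\section{The degree of a cocycle}\label{sec:degree}

In this section $A$ is a smooth loop in an arbitrary unitary group $U(d)$, so that the
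results also apply to exterior powers. The eigenvalues of a Hermitian matrix are denoted
by $\lambda_1\ge\dots\ge\lambda_d$.

\subsection{Definition and first properties}
For a matrix-valued function $X$, put $\U X(x)=A(x)^{-1}X(x+\alpha)A(x)$.
Differentiating \eqref{eq:cocycle} gives, for $n\ge1$,
\begin{equation}\label{eq:hn}
h_n:=\frac in\,A_n^{-1}A_n'=\frac1n\sum_{j=0}^{n-1}\U^jh_1 .
\end{equation}
The matrices $h_n(x)$ are Hermitian, and $\|h_n\|_0\le\|h_1\|_0$. Since $\U$ is unitary
on $L^2$, the mean ergodic theorem shows that $h_n$ converges in $L^2$ to a
$\U$-invariant function $h_\infty$. The eigenvalues of $h_\infty(x)$ are invariant under
the rotation, hence almost everywhere constant.

\begin{definition}
The \emph{degree} of $(\alpha,A)$ is the list $r_1(A)\ge\dots\ge r_d(A)$ of the
eigenvalues of $h_\infty$. We put $R_k(A)=r_1(A)+\dots+r_k(A)$.
\end{definition}

The function $\lambda_1$ is convex, and $h_{mn}=\frac1m\sum_{j=0}^{m-1}\U^{jn}h_n$.
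Therefore
\begin{equation}\label{eq:inf}
r_1(A)=\inf_{n\ge1}\int\lambda_1(h_n).
\end{equation}
The entries of the degree of the exterior power $\Lambda^kA$ are the sums
$r_{j_1}+\dots+r_{j_k}$ with $j_1<\dots<j_k$. In particular $R_k(A)=r_1(\Lambda^kA)$,
and \eqref{eq:inf} shows that \emph{each $R_k$ is upper semicontinuous in $A$}.

If $A$ takes values in $G$, then $h_n$ takes values in $i\g$, so $R_d=0$ and $R_k\ge0$
for all $k$. If moreover the degree is not zero, then $r_k>r_{k+1}$ for some $k$, and
$R_k>0$.

\subsection{Uniform convergence}

\begin{lemma}\label{lem:unif}
As $q\to\infty$, we have $\lambda_j(h_q)\to r_j$ for each $j$, and $\U^qh_q-h_q\to0$,
both uniformly on $\T$.
\end{lemma}

\begin{proof}
Let $f_q(x)$ be either $|\lambda_j(h_q(x))-r_j|$ or $\|h_{2q}(x)-h_q(x)\|$. Since
$\U^qh_q-h_q=2(h_{2q}-h_q)$, we must show that $f_q\to0$ uniformly. We know that
$\int f_q\to0$. By \eqref{eq:hn} we have $\|\U h_n-h_n\|_0=O(1/n)$, and Leibniz's rule
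gives $\|h_n'\|_0=O(n)$. Hence, for some $C>0$ independent of $q$,
\[
|f_q(x+\alpha)-f_q(x)|\le C/q,\qquad |f_q(x)-f_q(x')|\le Cq\,|x-x'| .
\]
Suppose that $f_q(x_0)\ge3C\delta$, where $0<\delta<1/4$. Then $f_q\ge C\delta$ on the
intervals of radius $\delta/q$ centred at the points $x_0+n\alpha$, $0\le n\le\delta q$.
These intervals are disjoint by \eqref{eq:cf}, so $\int f_q\ge2C\delta^3$. This is
impossible for large $q$.
\end{proof}

\subsection{Complex phases}
Suppose that $A$ extends to an entire function. Its Lyapunov exponent at height $y$ is
\[
L(A,y)=\lim_{n\to\infty}L_n(y)=\inf_{n\ge1}L_n(y),\qquad\text{where}\quad
L_n(y)=\frac1n\int\log\|A_n(x+iy)\|\,dx .
\]
The functions $L_n$ and $L(A,\cdot)$ vanish at $0$. They are convex, because
$\log\|A_n\|$ is subharmonic.

\begin{lemma}\label{lem:complex}
Uniformly in $n\ge1$, $x\in\T$ and $|y|\le1$,
\begin{equation}\label{eq:exp}
A_n(x+iy/n)=A_n(x)\big(I+y\,h_n(x)+O(y^2)\big).
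\end{equation}
The right derivative of $L(A,\cdot)$ at $0$ is $r_1(A)$. In particular,
\begin{equation}\label{eq:lower}
r_1(A)\,y\le L(A,y)\qquad\text{for } y\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $A$ is unitary on the real line, $\|A(z)\|\le e^{C|\im z|}$ for $|\im z|\le2$.
Thus $\|A_n(z)\|\le e^{2C}$ for $|\im z|\le2/n$. Cauchy's estimate gives $A_n''=O(n^2)$
for $|\im z|\le1/n$, and \eqref{eq:exp} is Taylor's formula.

By \eqref{eq:exp}, the right derivative of $L_n$ at $0$ is $\int\lambda_1(h_n)$, which
is at least $r_1$. By convexity $L_n(y)\ge r_1y$ for $y\ge0$, and \eqref{eq:lower}
follows. Conversely, $L(A,\cdot)\le L_n$ for every $n$, so by \eqref{eq:inf} the right
derivative of $L(A,\cdot)$ at $0$ is at most $r_1$.
\end{proof}

\section{Perturbations of cocycles of non-zero degree}\label{sec:nonzero}

\subsection{Synopsis}
This section is devoted to the following statement.

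\begin{proposition}\label{prop:lower}
Let $A$ be a polynomial loop in $G$, and let $1\le k<d$ be such that
$r_k(A)>r_{k+1}(A)$. Then $R_k(A)\in2\pi\Z$, and every neighbourhood of $A$ in
$C^\infty(\T,G)$ contains a loop $\tilde A$ with $R_k(\tilde A)<R_k(A)$.
\end{proposition}

The model case, from \cite{Kr01}, is the loop $\diag(e^{-2\pi ix},e^{2\pi ix})$ in
$SU(2)$, for which $r_1=2\pi$. After multiplication by a constant rotation of angle $t$,
the eigenvalues of $h_2$ become $\pm2\pi\cos t$, so $r_1$ drops by \eqref{eq:inf}. We
shall find the same second-order loss in general, without first bringing the cocycle
close to a model.

\subsection{Notation}
Until the end of the section, $G$ and $\g$ act on $W=\Lambda^k\C^d$, and $h_n$, $\U$,
$L$ refer to this representation. The two largest entries of the degree of $A$ on $W$
are $r=R_k(A)>0$ and $r'=r-r_k+r_{k+1}<r$.

Fix a basis $(v_l)$ of $\g$. For an endomorphism $P$ of $W$, put
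\[
\kappa(P)=\re\sum_l\tr\big(Pv_l(I-P)v_l\big).
\]
Let $W_0\subset W$ be the subspace killed by $\g$, and let $\mathcal P$ be the compact
set of orthogonal projections onto lines in $W_0^\perp$. For $\Pi\in\mathcal P$ we have
$\kappa(\Pi)=-\sum_l\|(I-\Pi)v_l\Pi\|^2$. This could vanish only if the range of $\Pi$
were $\g$-invariant. An invariant line is killed by $[\g,\g]=\g$, so it lies in $W_0$.
Therefore \emph{$\kappa<0$ on a neighbourhood of $\mathcal P$}.

\subsection{Domination and quantization}

\begin{lemma}\label{lem:dom}
There are arbitrarily small $\eps>0$ such that $(\alpha,A(\cdot+i\eps))$ is dominated,
with projections $P$ that satisfy $\kappa(P)<0$ at every point.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:unif}; all terms $o(1)$ are uniform in $x$ as $q\to\infty$. For
large $q$, the top eigenvalue $r+o(1)$ of $h_q(x)$ is simple, and the others are at most
$r'+o(1)$. Let $\Pi(x)$ be its spectral projection. Since $h_q(x)$ kills $W_0$ and
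$r>0$, we have $\Pi(x)\in\mathcal P$. Since $\U^qh_q=h_q+o(1)$, the spectral gap gives
\[
A_q(x)^{-1}\Pi(x+q\alpha)A_q(x)=\Pi(x)+o(1).
\]
Fix $\sigma>0$. Take $w\in\Cone_\sigma(x)$ with $|\Pi(x)w|=1$, and put
$w'=A_q(x+iy/q)w$, where $y>0$ is small. By \eqref{eq:exp} and the unitarity of
$A_q(x)$,
\begin{align*}
|\Pi(x+q\alpha)w'|&=1+yr+O(y^2)+o(1),\\
|w'-\Pi(x+q\alpha)w'|&\le\sigma(1+yr')+O(y^2)+o(1),
\end{align*}
where the constants in $O(y^2)$ do not depend on $q$ or $x$. As $r'<r$, the hypothesis
of Theorem~\ref{thm:cone} holds for $F=A(\cdot+iy/q)$ and $n=q$, provided that we choose
first $y$ small and then $q$ large.

Apply this to both $\sigma=\delta$ and $\sigma=1/\delta$, with $\delta$ small. The range
and the kernel of $P$ are then $O(\delta)$-close to those of $\Pi$, so
$\|P-\Pi\|=O(\delta)$. For $\delta$ small enough this gives $\kappa(P)<0$, and we take
$\eps=y/q$.
\end{proof}

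Fix such an $\eps$. Let $V$ be a $\g$-valued trigonometric polynomial, and put
$A^t=Ae^{tV}$. By Theorem~\ref{thm:cone}, applied to $A^t(\cdot+i\eps+s)$ with $(s,t)$
near $0\in\C^2$, the projections extend to a holomorphic family $P^t(z)$, defined for
$\im z$ near $\eps$ and $t$ near $0$.

The kernels of the $P^0(x+i\eps)$, $x\in\T$, form a smooth one-parameter family of
complex hyperplanes, so their union has measure zero. Choose $w$ outside it. Then
$u^t=P^tw$ does not vanish, after shrinking the domain, and
\begin{equation}\label{eq:mu}
A^t(z)u^t(z)=\mu^t(z)\,u^t(z+\alpha)
\end{equation}
for a periodic holomorphic function $\mu^t$ without zeros. By \eqref{eq:dom},
\begin{equation}\label{eq:Lmu}
L(A^t,y)=\int\log|\mu^t(x+iy)|\,dx\qquad\text{for $y$ near $\eps$ and real $t$ near $0$}.
\end{equation}
By the argument principle, $L(A,\cdot)$ is thus affine near $\eps$, with slope in
$2\pi\Z$.

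Now let $\eps\to0$. By convexity and Lemma~\ref{lem:complex}, these slopes tend to $r$.
Hence $r\in2\pi\Z$, which is the first assertion of Proposition~\ref{prop:lower}.
Moreover, the slope equals $r$ once $\eps$ is small enough. We fix such an $\eps$ from
now on. By convexity $L(A,\cdot)$ is linear on $[0,\eps]$, so
\begin{equation}\label{eq:linear}
L(A,\eps)=r\eps .
\end{equation}

\subsection{The second variation}\label{sec:variation}

\begin{lemma}\label{lem:second}
There is a $\g$-valued trigonometric polynomial $V$ such that the second derivative of
$t\mapsto L(Ae^{tV},\eps)$ at $t=0$ is negative.
\end{lemma}

\begin{proof}
All functions are evaluated on the line $\im z=\eps$, and a dot denotes $d/dt$. Write
$P^t=u^t\xi^t$, where $\xi^t$ is a linear form. Then $\xi^tu^t=1$ and
$\xi^t(z+\alpha)A^t(z)=\mu^t(z)\xi^t(z)$. Differentiate \eqref{eq:mu}, using
$\dot A^t=A^tV$, and apply $\xi^t(z+\alpha)$. This gives
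\[
\dot\mu^t/\mu^t=\tr(P^tV)+\xi^t\dot u^t-(\xi^t\dot u^t)(\cdot+\alpha).
\]
By \eqref{eq:Lmu}, the first derivative of $L(A^t,\eps)$ is $\re\int\tr(P^tV)$. The
second derivative at $0$ is therefore
\[
D(V)=\re\int\tr(\dot PV),
\]
where $P$, $Q=I-P$ and $\dot P$ are now taken at $t=0$.

The invariance of $P^t$ reads $P^t=e^{-tV}(\U P^t)e^{tV}$. Hence
\[
\dot P=\U\dot P+PVQ-QVP .
\]
Also $\dot P=P\dot PQ+Q\dot PP$, because $P^t$ is a projection. The operator $\U$
preserves the functions of the form $PXQ$ and those of the form $QXP$. By
\eqref{eq:dom}, and since $P$ has rank one, $\U^n(PXQ)$ and $\U^{-n}(QXP)$ decay
exponentially as $n\to+\infty$, for every bounded $X$. Solving for the two blocks of
$\dot P$, we obtain
\begin{equation}\label{eq:Pdot}
\dot P=\sum_{n\ge0}\U^n(PVQ)+\sum_{n<0}\U^{n}(QVP).
\end{equation}

Define $\kappa_n=\re\sum_l\int\tr\big(\U^n(Pv_lQ)\,v_l\big)$ for $n\ge0$, and define
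$\kappa_n$ for $n<0$ by the same formula with $P$ and $Q$ exchanged. The sequence
$(\kappa_n)$ is summable, and $\kappa_0=\int\kappa(P)<0$. For $j\ge1$, formula
\eqref{eq:Pdot} and the identity $\cos a\cos b+\sin a\sin b=\cos(a-b)$ give
\[
\sum_l\Big(D\big(\cos(2\pi jz)\,v_l\big)+D\big(\sin(2\pi jz)\,v_l\big)\Big)
=\sum_{n\in\Z}\kappa_n\cos(2\pi jn\alpha).
\]
As $\alpha$ is irrational, the average of the right side over $1\le j\le J$ tends to
$\kappa_0<0$ when $J\to\infty$. So for some $j$, one of the terms on the left is
negative.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:lower}]
With $V$ as in Lemma~\ref{lem:second}, there are arbitrarily small real $t$ for which
$L(A^t,\eps)<L(A,\eps)$. For such $t$, the loop $A^t$ is entire and takes values in $G$
on the real line. By \eqref{eq:lower} and \eqref{eq:linear},
\[
R_k(A^t)\,\eps\le L(A^t,\eps)<L(A,\eps)=R_k(A)\,\eps . \qedhere
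\]
\end{proof}

\section{Cocycles of degree zero}\label{sec:zero}

\subsection{Synopsis}
We return to the representation $G\subset U(d)$, and prove the following.

\begin{proposition}\label{prop:zero}
Suppose that $G$ is simply connected. If $A$ is a polynomial loop in $G$ and
$(\alpha,A)$ has degree zero, then $(\alpha,A)$ is a limit of reducible cocycles in
$SW^\infty_\alpha(\T,G)$.
\end{proposition}

If we had $A=Z(\cdot+\alpha)SZ^{-1}$ with $S$ constant, then $b=Z'Z^{-1}$ would solve
the \emph{linear} equation
\[
A'=b(\cdot+\alpha)A-Ab .
\]
We solve this equation up to an exponentially small error, and then integrate $b$.

\subsection{Notation}
Write $A(x)=\sum_{|k|\le K}\hat A(k)e^{2\pi ikx}$ and $\omega=e^{2\pi i\alpha}$. For
every $n\in\Z$, the iterate $A_n$ is a trigonometric polynomial of order at most $K|n|$.

The objects constructed below depend on the denominator $q$. Such a family $f$ is
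\emph{tempered} if for every $s$ there is $N$ with $\|f\|_s=O(q^N)$. It is
\emph{negligible} if $\|f\|_s=O(q^{-N})$ for all $s$ and $N$. We use the same words on a
fixed interval. The product of a tempered family and a negligible one is negligible.

\subsection{A linear relation between the iterates}

\begin{lemma}\label{lem:relation}
There is $c>0$ such that, for all large $q$, one can find complex numbers $\gamma_n$,
$|n|<q$, with $\gamma_0=1$, $|\gamma_n|\le1$ and
\begin{equation}\label{eq:relation}
\Big\|\sum_{|n|<q}\gamma_n\,\omega^{kn}A_n\Big\|_0\le e^{-cq}
\qquad\text{for all }|k|\le K .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=1/(4(2K+1)d^2)$. Since the degree is zero, Lemma~\ref{lem:unif} provides
$p\ge1$ with $\|h_p\|_0\le\eta/2$. By \eqref{eq:exp}, we can fix $\eps>0$ so small that
$\|A_p(x\pm i\eps)\|\le e^{\eta\eps p}$ for all $x$. Then
$\|A_n(x\pm i\eps)\|\le Ce^{\eta\eps n}$ for all $n\ge0$, and the Fourier coefficients
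of $A_n$ satisfy $\|\hat A_n(j)\|\le Ce^{\eta\eps n-2\pi\eps|j|}$. Consequently
\begin{equation}\label{eq:tail}
\sum_{|j|>\eta q}\|\hat A_n(j)\|=O(e^{-5\eta\eps q})
\qquad\text{uniformly for }0\le n<q .
\end{equation}
Consider the homogeneous linear system
\[
\sum_{n=0}^{q-1}c_n\,\omega^{kn}\hat A_n(j)=0,\qquad |k|\le K,\quad|j|\le\eta q .
\]
It has $q$ unknowns $c_n\in\C$, and at most $(2K+1)d^2(2\eta q+1)=q/2+O(1)$ scalar
equations. For large $q$ it has a non-zero solution. Normalize it so that
$\max_n|c_n|=1$ and $c_m=1$ for some $m$. By \eqref{eq:tail},
\[
\Big\|\sum_{n=0}^{q-1}c_n\,\omega^{kn}A_n\Big\|_0=O(qe^{-5\eta\eps q})
\qquad\text{for all }|k|\le K .
\]
Put $\gamma_n=c_{n+m}$ when $0\le n+m<q$, and $\gamma_n=0$ otherwise. By
\eqref{eq:cocycle},
\[
\sum_{n=0}^{q-1}c_n\,\omega^{kn}A_n(x-m\alpha)
=\omega^{km}\Big(\sum_{|n|<q}\gamma_n\,\omega^{kn}A_n(x)\Big)A_m(x-m\alpha).
\]
Since $A_m$ is unitary, \eqref{eq:relation} follows with $c=\eta\eps$.
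\end{proof}

\subsection{Approximate solution of the linear equation}

\begin{lemma}\label{lem:b}
There is a tempered family $b:\T\to\g$ such that $A'-b(\cdot+\alpha)A+Ab$ is negligible.
\end{lemma}

\begin{proof}
With $\gamma_n$ as in Lemma~\ref{lem:relation}, define
\[
\beta(x)=2\pi i\sum_{0<|n|<q}\frac{\gamma_n}{1-\omega^n}\,A_n(x).
\]
By \eqref{eq:cf} we have $|1-\omega^n|\ge2/q$ in this sum, so $\|\beta\|_0\le2\pi q^2$.
Next, let
\[
\Delta(x,\zeta)=2\pi i\sum_{|k|\le K}\hat A(k)\,e^{2\pi ikx}\,\frac{\zeta^k-1}{\zeta-1}.
\]
This is a Laurent polynomial $\sum_{|k|\le K}\Delta_k(x)\zeta^k$, whose coefficients do
not depend on $q$. It satisfies
\[
\Delta(x,1)=A'(x),\qquad
\Delta(x,\omega^n)=2\pi i\,\frac{A(x+n\alpha)-A(x)}{\omega^n-1}\quad(n\ne0).
\]
By \eqref{eq:cocycle}, $A_n(x+\alpha)A(x)=A(x+n\alpha)A_n(x)$. Therefore
\[
\beta(x+\alpha)A(x)-A(x)\beta(x)
=-\sum_{0<|n|<q}\gamma_n\,\Delta(x,\omega^n)A_n(x).
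\]
The term $n=0$, missing from this sum, is $\gamma_0\Delta(x,1)A_0(x)=A'(x)$. Hence
\begin{equation}\label{eq:key}
E:=A'-\beta(\cdot+\alpha)A+A\beta
=\sum_{|k|\le K}\Delta_k\sum_{|n|<q}\gamma_n\,\omega^{kn}A_n ,
\end{equation}
and \eqref{eq:relation} gives $\|E\|_0=O(e^{-cq})$. Both $\beta$ and $E$ are
trigonometric polynomials of order $O(q)$. By Bernstein's inequality, $\beta$ is
tempered and $E$ is negligible.

It remains to make $\beta$ take values in $\g$. Let $\pr$ be the orthogonal projection
of the space of $d\times d$ matrices onto $\g$, for the real scalar product
$\re\tr(X^*Y)$. It commutes with conjugation by $G$, and it fixes $A'A^{-1}$. So
$b=\pr\beta$ satisfies
\[
A'A^{-1}-b(\cdot+\alpha)+AbA^{-1}=\pr(EA^{-1}),
\]
and the right side is negligible.
\end{proof}

\subsection{Construction of the conjugation}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
We may assume that $0<\alpha<1$. Let $B:\R\to G$ be the solution of $B'=bB$ with
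$B(0)=I$. Since $b$ is tempered and $B$ is unitary, $B$ and $B^{-1}$ are tempered. Since
$b$ is periodic, $B(x+1)=B(x)M$ with $M=B(1)$. Put
\[
S(x)=B(x+\alpha)^{-1}A(x)B(x).
\]
Its derivative $S'=B(\cdot+\alpha)^{-1}\big(A'-b(\cdot+\alpha)A+Ab\big)B$ is negligible
by Lemma~\ref{lem:b}. So $S-S(0)$ is negligible on $[0,1]$.

Now $S(1)=M^{-1}S(0)M$, and hence $S(0)M-MS(0)$ is negligible. By
Theorem~\ref{thm:Loj}, there are commuting elements $\tilde S,\tilde M\in G$ such that
$\tilde S-S(0)$ and $\tilde M-M$ are negligible. Write $\tilde M=Me^X$ with $X\in\g$
negligible. By Theorem~\ref{thm:Borel}, we can also write $\tilde M=e^H$, where $H\in\g$
commutes with $\tilde S$.

Fix a smooth real function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$.
Define $\tilde B(x)=B(x)e^{\chi(x)X}$ on $[0,1]$, and extend it to $\R$ by
$\tilde B(x+1)=\tilde B(x)\tilde M$. The extension is smooth, because it equals
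$B(x-1)\tilde M$ on both sides of $x=1$. Moreover $\tilde B-B$ is negligible on $[0,2]$.
The map $Z(x)=\tilde B(x)e^{-xH}$ is $1$-periodic, so the loop
\[
\tilde A(x)=\tilde B(x+\alpha)\,\tilde S\,\tilde B(x)^{-1}
=Z(x+\alpha)\,\big(e^{\alpha H}\tilde S\big)\,Z(x)^{-1}
\]
defines a reducible cocycle. Comparing with $A(x)=B(x+\alpha)S(x)B(x)^{-1}$ on $[0,1]$,
we see that $\tilde A-A$ is negligible. Thus $\tilde A\to A$ in $C^\infty(\T,G)$ as
$q\to\infty$.
\end{proof}

\section{Proof of the global density theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $G$ is simply connected, and let $\mathcal O\subset C^\infty(\T,G)$
be open and non-empty. We show that $\mathcal O$ contains a reducible cocycle.

For a polynomial loop, the function $k\mapsto R_k$ vanishes at $k=0$ and $k=d$. By
Proposition~\ref{prop:lower}, it takes values in $2\pi\Z$ at the indices where its slope
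changes, and it is affine in between. So every $R_k$ is a non-negative integer multiple
of $2\pi/d!$. By Theorem~\ref{thm:PS}, $\mathcal O$ contains polynomial loops. We can
therefore choose among them a loop $A$ that minimizes $R_1+\dots+R_d$.

Suppose that the degree of $A$ is not zero, and take $k$ with $r_k(A)>r_{k+1}(A)$.
Consider the loops $\tilde A\in\mathcal O$ such that
\[
R_k(\tilde A)<R_k(A)\qquad\text{and}\qquad
R_j(\tilde A)<R_j(A)+\frac{2\pi}{d!}\quad\text{for all }j .
\]
By upper semicontinuity, each of these conditions is open, and those on the right hold
near $A$. By Proposition~\ref{prop:lower}, they define a non-empty open set, which must
contain a polynomial loop. For that loop $R_j(\tilde A)\le R_j(A)$ for all $j$, with
strict inequality for $j=k$. This contradicts the choice of $A$. So $A$ has degree zero,
and $\mathcal O$ contains a reducible cocycle by Proposition~\ref{prop:zero}.

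For general $G$, the universal cover $\tilde G$ is compact and semisimple. A loop
homotopic to constants lifts to a loop in $\tilde G$, which is a limit of reducible
cocycles by what we have just proved. The projections of these cocycles to $G$ are
reducible, and they converge to the given loop. Conversely, a loop
$Z(\cdot+\alpha)SZ^{-1}$ is homotopic to $ZZ^{-1}=I$, and homotopy classes are closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iterate}]
The number $m\alpha$ is irrational, so Theorem~\ref{thm:main} applies to
$(m\alpha,A_m)$. The approximating cocycles and their conjugations are $1$-periodic, and
in particular $m$-periodic.
\end{proof}

\end{document}
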